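# Spaces of symplectic ellipsoid embeddings in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that ECH capacities control families of symplectic embeddings. If the capacities of a union of ellipsoids, shifted by $m$ places, lie below those of a convex toric domain of larger volume, then the h-principle holds for families of dimension up to $2m+1$. We also prove packing stability for families. We determine the whole weak homotopy type of the embedding space in two cases: when the ellipsoid is contained in the target, and when the target is a ball, over the entire Fibonacci staircase. In particular we answer a question of Munteanu.

## 1. Introduction

For $0<a\le b$ let $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\}$. Throughout, $X=\bigsqcup_{i=1}^r E(a_i,b_i)$. The target $Y\subset\mathbb C^2$ is the interior of a convex toric domain $\{\pi(|z_1|^2,|z_2|^2)\in\Omega\}$, where $\Omega$ is the region under a concave nonincreasing function $f:[0,c]\to[0,\infty)$. Put $d=f(0)>0$. Examples are open ellipsoids, open polydiscs and the open ball $B(c)$. A dilate such as $\lambda Y$ has areas multiplied by $\lambda$.

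Let $\mathrm{Emb}(X,Y)$ be the space of symplectic embeddings, with the $C^\infty$ topology. Taking 1-jets at the centres gives the *frame map*
$$\mathrm{Emb}(X,Y)\longrightarrow \mathrm{Fr}(Y)$$
to the space of $r$ symplectic frames at distinct points. A map is *$n$-connected* if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. We write $\simeq$ for weak homotopy equivalence and $c_j$ for the ECH capacities.

### Previous results

Existence and uniqueness up to isotopy are well understood. By McDuff [M2, M3] and Cristofaro-Gardiner [CG], ECH capacities give a sharp obstruction to embedding an ellipsoid in $Y$, and the embedding space is connected. McDuff and Schlenk [MSc] found the Fibonacci staircase that describes when an ellipsoid embeds in a ball. By packing stability (Biran [Bi], Buse–Hind [BH], Edtmair [Ed]), volume is the only obstruction for many equal balls or for a thin ellipsoid.

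Higher homotopy groups have been studied mainly for balls in rational surfaces, starting with Lalonde–Pinsonnault [LP]. Most results concern few balls; see [ALLP]. For any number of balls in $\mathbb{CP}^2$, Anjos, Kędra and Pinsonnault [AKP] proved that the frame map is an equivalence if the sum of the capacities is less than the area of a line. For $r$ equal balls, this means filling less than $1/r$ of the volume.

For ellipsoids, Munteanu [Mu] considered the loop $\Phi$ that rotates $z_1$ once counterclockwise and then $z_2$ once clockwise. He proved that it is noncontractible in $\mathrm{Emb}(E(a,b),E(c,d))$ if $a<c<b<d$ and $c<2a$. He asked what happens if $2a<c<b<d$ [Mu, Open question 1.5]. Chaidez and Munteanu [CM] showed, in all dimensions and under similar inequalities, that the torus of rotations injects in mod 2 homology. These results detect particular classes but do not compute the homotopy groups.

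### New results

**Theorem A.** *Suppose $\operatorname{vol}X<\operatorname{vol}Y$, and for some integer $m\ge0$,*
$$c_{j+m}(X)<c_j(Y)\qquad\text{for all }j\ge1.$$
*Then the frame map is $(2m+1)$-connected.*

The case $m=0$ contains the existence and connectedness theorems for ellipsoids quoted above.

**Theorem B (packing stability in families).** *If $\operatorname{vol}X<\operatorname{vol}Y$, $n\geq 0$ and $(n+4)\max_i a_i<\min(c,d)$, then the frame map is $n$-connected.*

Both theorems also hold for $Y=\mathbb{CP}^2$ with lines of area $c=d$, using the capacities of $B(c)$. For $r$ equal balls filling *any* fraction less than one of a ball or of $\mathbb{CP}^2$, the frame map is thus $n$-connected for all $n\le\sqrt r-4$.

For a single ellipsoid $E=E(a,b)$, put
$$k=\lceil c/a\rceil-1,\qquad l=\lceil 2c/a\rceil-1 .$$

**Theorem C.** *Suppose $E\subset Y$, that is, $a<c$ and $b<d$. Then*
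$$\mathrm{Emb}(E,Y)\simeq\begin{cases}U(2)& b<c,\\ T^2& c\le b,\ k=1,\\ S^1\times(S^3\vee S^{2k-1}\vee S^{2k})& c\le b,\ k\ge2.\end{cases}$$
*In the second case the equivalence is the inclusion of the rotations, so $\Phi$ has infinite order. In the other two cases $\Phi$ is contractible.*

This answers Munteanu's question: his loop is contractible when $2a<c<b<d$.

Theorem C also shows that Theorem A is sharp for every $m$. If $c\le b$, then $c_{j+k-1}(E(a,b))\le c_j(E(ka,b))<c_j(Y)$ for $j\geq1$. So Theorem A applies with $m=k-1$, while the group $H_{2k-1}$ shows that the frame map is not $2k$-connected.

**Theorem D.** *Suppose $E$ embeds in $B(c)$, and either $b\le7a$ or $b<21c/8$. Then $\mathrm{Emb}(E,B(c))\simeq U(2)\times \mathcal F$, where*
$$\mathcal F\simeq\begin{cases}\text{a point}& b<c,\\ S^{2k-3}& c\le b<2c,\\ T^2& 2c\le b,\ k=2,\\ S^{2k-3}\vee S^{2l-9}\vee S^{2l-8}& 2c\le b,\ k\ge3.\end{cases}$$

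The Fibonacci staircase occupies $1\le b/a\le(7+3\sqrt5)/2<7$. So Theorem D covers all of it, for every size of ball that admits an embedding.

### Method

All four theorems follow from Theorem E in §2. It identifies the embedding space with the space of almost complex structures whose weighted Seshadri constant exceeds one.

For a single Kähler structure, the passage from Seshadri constants to embeddings is due to McDuff–Polterovich [MP]; see [EV, Ev] for ellipsoids. The use of spaces of almost complex structures follows McDuff [M1]. The main difficulty is that we need a Nakai–Moishezon criterion for *every* tame structure on arbitrarily large blow-ups, whereas Zhang's criterion [Z] covers up to nine blow-ups of $\mathbb{CP}^2$. We obtain it from Sullivan's duality [Su] and positivity of intersections between curves and currents, a combination that Cattalani [Ca] used to construct taming forms.

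## 2. A model for the embedding space

### Compactifications

Call $Y$ *polygonal* if $\Omega$ is a Delzant polygon with rational vertices and right angles at $(c,0)$ and $(0,d)$. Then $Y=M\setminus D$, where $(M,\omega)$ is the toric surface of $\Omega$ and $D$ is the union of the spheres $D_j$ over the edges off the axes. For any $Y$ and $0<\lambda<\lambda'$, there is a polygonal domain between $\lambda Y$ and $\lambda'Y$: approximate by a rational polygon and cut corners.

We also allow $M=\mathbb{CP}^2$, scaled so that $c$ is rational, with $D$ a line or empty. Until the end of §5, $Y=M\setminus D$ is of one of these kinds.

Let $\mathcal J$ be the space of $\omega$-tame almost complex structures for which all components of $D$ are holomorphic. If $J_0$ is the toric Kähler structure, the Cayley transform $J\mapsto(J+J_0)^{-1}(J-J_0)$ identifies $\mathcal J$ with the sections of a family of convex sets. So such structures can be patched by partitions of unity.

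### The model

Define two spaces.

* $\mathcal Z$ consists of pairs $(u,J)$, where $J\in\mathcal J$ and $u$ is the germ along $X$ of a symplectic embedding into $Y$ with $u^*J=i$.
* $\mathcal P$ consists of pairs $(\varphi,J)$, where $J\in\mathcal J$ and $\varphi$ is an $r$-tuple of germs of embeddings $(\mathbb C^2,0)\to Y$ with distinct centres and $\varphi^*J=i$. These charts need not be symplectic.

As usual for germs, a continuous family over a compact polyhedron is one with continuously varying representatives on a common neighbourhood. Homotopy groups, homology and openness refer to such families.

A compact family in $\mathrm{Emb}(X,Y)$ extends to a neighbourhood of $X$: extend it smoothly and apply Moser's argument relative to $X$. This also works relative to the boundary of a parameter disc. Together with the convexity of $\mathcal J$, it gives $\mathcal Z\simeq\mathrm{Emb}(X,Y)$.

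Similarly, taking 1-jets identifies $\mathcal P$ up to weak equivalence with the space of $r$-tuples of frames $A$ such that $A^*\omega$ tames $i$. Since the forms taming $i$ form a convex set, $\mathcal P\simeq\mathrm{Fr}(Y)$. Restriction $\mathcal Z\to\mathcal P$ then corresponds to the frame map.

An *irreducible curve* is the image of a simple $J$-holomorphic map from a closed connected surface. An *effective curve* is a positive integer combination of these. A branch of a curve through the $i$th centre has *type* $(p,q)$ if the coordinates $z_1,z_2$ of the chart vanish on it to orders $p,q$, one of which may be infinite. Put
$$v(C)=\sum_i\ \sum_{\text{branches at the }i\text{th centre}}\min(a_ip,\,b_iq).$$
An irreducible curve is *obstructive* if $v(C)\ge\omega(C)$. Let $\mathcal G\subset\mathcal P$ be the set of pairs with no obstructive curve.

**Theorem E.** *If $\operatorname{vol}X<\operatorname{vol}Y$, then $\mathcal G$ is open in $\mathcal P$, and restriction is a weak equivalence $\mathcal Z\to\mathcal G$.*

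### Blow-ups

Normalize $d^c$ so that $d^c\log|z|^2=d\theta/2\pi$. For rational $a\le b$, choose $N$ with $Na,Nb$ integers, and put
$$g=\tfrac1N\log\big(|z_1|^{2Na}+|z_2|^{2Nb}\big).$$
The Euclidean algorithm gives a sequence of toric blow-ups that makes the ideal $(z_1^{Na},z_2^{Nb})$ locally principal. The first $\lceil b/a\rceil$ centres lie on the strict transform of the $z_2$-axis. The others are intersection points of exceptional curves.

If $X$ has rational parameters, do this in each chart to obtain an almost complex manifold $\widetilde M$. The ideal becomes $\mathcal O(-NW)$ with $W=\sum w_jE_j$, where the $E_j$ are the total exceptional classes and $(w_j)$ is the weight sequence of $X$ [M2]. We have $w_j\le\max a_i$ and $\sum w_j^2=2\operatorname{vol}X$. If the strict transform of $C$ has class $A=B-\sum m_jE_j$, then $m_j\ge0$ and
$$v(C)=W\cdot A=\sum m_jw_j. \tag{1}$$

Let $\zeta$ be a cutoff supported in the charts and equal to one near the centres. Then $dd^c(\zeta g)$ extends to a smooth form on $\widetilde M$ of class $-W$. It is nonnegative near the exceptional locus. Hence $W\cdot Z\le0$ for each exceptional component $Z$.

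### Results used

We use positivity of intersections, Gromov compactness, and the adjunction inequality $A^2+K\cdot A\ge 2\,\mathrm{genus}-2$, with equality exactly for embedded curves. Here $K$ is the canonical class. We also use the following.

**(T)** *If $A\in H_2(\widetilde M;\mathbb Z)$ has $A^2-K\cdot A\ge0$ and $\omega(A)>0$, then $A$ is represented by an effective curve.*

Indeed, the lifted $J$ is tamed by small perturbations of the pullback of $\omega$, and these are negative on $K-A$. Since $b^+=1$ and $b_1=0$, wall crossing gives $SW(A)\ne0$. Taubes's theorem then gives a curve for every tame structure [T, LL]; see [Z, §2.1].

**(R)** *Consider smooth $n$-parameter families of almost complex structures, fixed outside an open set $V$. For a generic family, a simple curve of class $A$ meeting $V$ can occur only if $n+2\,\mathrm{genus}-2-2K\cdot A\ge0$* [W, Lecture 7]. By adjunction, this implies $n+A^2-K\cdot A\ge0$.

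**(E)** ECH capacities are monotone, scale linearly, and satisfy $c_j^2/j\to4\operatorname{vol}$ [H1, CHR]. Those of $E(a,b)$ are the numbers $ia+i'b$ with $i,i'\in\mathbb Z_{\geq0}$, in increasing order. The open balls $B(w_j)$ embed disjointly in $X$ [M2], so
$$\sum m_jw_j\le c_\ell(X),\qquad \ell=\sum m_j(m_j+1)/2. \tag{2}$$
Finally, $c_j(Y)$ is the least $\Omega$-length of a convex lattice path that, together with the axes, encloses $j+1$ lattice points [H2, Proposition 5.6]. An edge of lattice length $n$ and primitive outward normal $\nu$ has $\Omega$-length $n\max_\Omega\langle\nu,\cdot\rangle$.

## 3. Positive currents

Let $N$ be a closed almost Hermitian four-manifold. For a 2-form $\eta$ and a complex tangent line $L$, write $\eta(L)=\eta(e,Je)$, where $e\in L$ is a unit vector.

A *positive current* is a functional $T(\eta)=\int\eta(L)\,d\mu(L)$, where $\mu$ is a finite positive measure on the bundle of complex tangent lines. Its mass measure $\|T\|$ is the pushforward of $\mu$ to $N$. It is *closed* if it vanishes on exact forms.

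Statements of the following kind are known; compare [El] for (b) and [Ca] for (c). We prove the form we need.

**Lemma 1.** *Let $T$ be a closed positive current and $C$ an irreducible curve.*

(a) *$\|T\|(B_\rho(x))=O(\rho^2)$, uniformly in $x$.*

(b) *$\mathbf 1_CT$ is a nonnegative multiple of the current of integration over $C$.*

(c) *If $\|T\|(C)=0$, then $[T]\cdot[C]\ge0$.*

*Proof.* The letter $\Lambda$ denotes various positive constants.

(a) Take coordinates $y$ centred at $x$ in which the Hermitian structure is standard at $x$. Let $\alpha_0$ be the radial primitive of $\omega_0$, so $|\alpha_0|=|y|/2$. Let $h$ be a nonincreasing cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $m(\rho)=T(h(|y|/\rho)\omega_0)$.

On a complex line, both $\omega_0$ and Euclidean area equal $1+O(|y|)$. So $T(d(h(|y|/\rho)\alpha_0))=0$ gives $m\le(1+\Lambda\rho)\rho m'/2$. Hence $e^{2\Lambda\rho}m/\rho^2$ is nondecreasing for small $\rho$, which proves (a).

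(b) Near an embedded point of $C$, write $C=\{w=0\}$ with $dw$ surjective and complex linear along $C$. Put $w=\rho e^{i\theta}$, and let $|dw|$ be the operator norm of $dw$ on $L$. Since $dw\circ J=i\,dw+O(\rho)$,
$$(\rho\,d\rho\wedge d\theta)(L)\ge\tfrac12|dw|^2-\Lambda\rho^2 .$$
Let $\kappa=1/|\log\rho|$, so that $\rho\kappa'=\kappa^2$. Let $\chi_n=\chi(n\kappa)$, where $\chi$ is nondecreasing, $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Then $\kappa_n=\chi_n\kappa$ satisfies $\kappa_n^2\le\rho\kappa_n'\le\Lambda$.

For a cutoff $\zeta$ in the chart, put $I_n=\int\zeta^2(\kappa_n|dw|/\rho)^2d\mu$. The identity $T(d(\zeta^2\kappa_nd\theta))=0$ and Cauchy–Schwarz give
$$\tfrac12I_n-\Lambda\le\Lambda I_n^{1/2}.$$
So $I_n$ is bounded, and $\zeta\kappa|dw|/\rho$ is square integrable on the complement of $C$.

Now $|d\chi_n|\le\Lambda\kappa|dw|/\rho$ on $L$, and $d\chi_n$ is supported in $\{0<\kappa\le2/n\}$. By dominated convergence, $\mathbf 1_{N\setminus C}T=\lim\chi_nT$ is closed in the chart. Hence so is $\mathbf 1_CT$.

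Testing $\mathbf 1_CT$ on $d(w\gamma)$ and $d(\bar w\gamma)$, for 1-forms $\gamma$, shows that it depends only on the restriction of a form to $C$. It is therefore a closed top-dimensional current on the connected regular part of $C$, hence a constant multiple of integration. By (a), the finitely many singular points carry no mass.

(c) Near the diagonal of $N\times N$, use coordinates $(x,\xi)$ with $\xi=\exp_x^{-1}y\in T_xN$. Let $\Psi$ be a global angular form on the unit sphere bundle. It restricts to the normalized round volume form on each fibre, and $d\Psi$ is pulled back from $N$. With $h$ as in (a), the form
$$\tau_\varepsilon=-d\big(h(|\xi|/\varepsilon)\Psi\big)$$
extends smoothly over the diagonal and is Poincaré dual to it. We claim that for all complex lines $L,L'$,
$$\tau_\varepsilon(L\times L')\ge-\Lambda\varepsilon^{-2}. \tag{3}$$

In a local unitary trivialization of $TN$, the restriction of $d\xi$ to $L\times L'$ is $A+O(\varepsilon)$, where $A$ is complex linear and bounded. Put $\delta=|\det_{\mathbb C}A|$. The real singular values of $A$ occur in equal pairs. So the $3\times3$ minors of $d\xi$ are $O(\delta+\varepsilon)$, and its real determinant is $\delta^2+O(\varepsilon\delta+\varepsilon^2)$.

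Apart from the fibre volume form, every term of $\Psi$ has at most two factors $d(\xi/|\xi|)$. Hence for $\varepsilon/2\le|\xi|\le\varepsilon$,
$$(d|\xi|\wedge\Psi)(L\times L')\ge\Lambda^{-1}\varepsilon^{-3}\delta^2-\Lambda\varepsilon^{-2}\delta-\Lambda\varepsilon^{-1}\ge-O(\varepsilon^{-1}).$$
Multiplying by $-h'/\varepsilon\ge0$ and adding the bounded term $-h\,d\Psi$ proves (3).

By Fubini's theorem and (a) applied to $C$,
$$[T]\cdot[C]=(T\times C)(\tau_\varepsilon)\ge-\Lambda\,\|T\|\{x:\operatorname{dist}(x,C)\le\varepsilon\}.$$
The right side tends to zero with $\varepsilon$. ∎

## 4. A Nakai–Moishezon criterion

### The local model

Put $\mu_j=\pi|z_j|^2$, $H=\mu_1/a+\mu_2/b$ and $\alpha_0=\sum\mu_j\,d\theta_j/2\pi$. For a smooth nondecreasing function $\sigma$, define
$$P_\sigma(z)=\big(e^{\sigma(H)/2a}z_1,\ e^{\sigma(H)/2b}z_2\big).$$
This map preserves the orbits of the flow $(e^{t/2a}z_1,e^{t/2b}z_2)$, and acts on each by $t\mapsto t+\sigma(H)$. So it is a diffeomorphism onto its image.

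Let $x_j=\log(\pi|(P_\sigma)_j|^2)$, and define $\psi$ by
$$\psi\circ P_\sigma=\mu_1+\mu_2+H\sigma(H)-\textstyle\int^H\sigma .$$
Then $d\psi=\sum\mu_j\,dx_j$, so $d^c\psi=(P_\sigma)_*\alpha_0$. Off the axes, the matrix $\partial x/\partial\mu=\operatorname{diag}(1/\mu_j)+\sigma'\,\nabla H\,\nabla H^{T}$ is positive definite. So the nondegenerate form $(P_\sigma)_*\omega_0=dd^c\psi$ is Kähler.

We use two choices of $\sigma$.

* Let $\sigma$ be defined on $(1,\infty)$, equal to $\log(H-1)$ near $1$, and zero for $H\ge1+\delta$. Write $P=P_\sigma:\mathbb C^2\setminus E\to\mathbb C^2\setminus0$. The germ of $P_*\alpha_0$ at $0$ does not depend on $\delta$, and near $0$,
$$\psi=\max(a\log|z_1|^2,\ b\log|z_2|^2)+O(1). \tag{4}$$
* Let $\sigma_\varepsilon$ be constant on $[0,1+\varepsilon]$ and equal to $\sigma$ on $[1+2\varepsilon,\infty)$. Then $P_\varepsilon=P_{\sigma_\varepsilon}$ is a diffeomorphism of $\mathbb C^2$. On $(1+\varepsilon)E$ it is a positive diagonal linear map. The forms $P_{\varepsilon*}\alpha_0$ and $P_*\alpha_0$ agree outside a neighbourhood of $0$ that shrinks to $0$ with $\varepsilon$.

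We apply these constructions to each component of $X$.

### The criterion

For $(\varphi,J)\in\mathcal P$, let $\alpha_\varphi$ be the radial primitive of $\varphi^*\omega$. An *inflating form* is a smooth 1-form $\beta$ on $M$ minus the centres such that:

1. $\omega+d\beta$ tames $J$;
2. $\beta=0$ near the nodes of $D$;
3. $\varphi^*\beta=P_*\alpha_0-\alpha_\varphi$ near $0$.

These conditions are convex in $\beta$.

**Proposition 2.** *Suppose $\operatorname{vol}X<\operatorname{vol}Y$. A pair $(\varphi,J)$ lies in $\mathcal G$ if and only if it has an inflating form.*

*Proof.* Suppose $\beta$ exists. On a branch of type $(p,q)$, the function $\psi$ is subharmonic, with Lelong number $\min(ap,bq)$ by (4). Stokes' theorem gives
$$0<\int_{C\setminus\text{centres}}(\omega+d\beta)=\omega(C)-v(C).$$
So the pair lies in $\mathcal G$. Conversely, suppose it lies in $\mathcal G$.

*Step 1: rational parameters.* Enlarge all parameters strictly to obtain a rational $X''$ with $\operatorname{vol}X''<\operatorname{vol}Y$. The class $[\omega]-W''$ has positive square, so a multiple of it is effective by (T). By (1) and positivity of intersections, $v''(C)\le\omega(C)$ for all but finitely many irreducible $C$.

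Choose a rational $X'$ with parameters strictly between those of $X$ and $X''$, and close enough to $X$ to handle the finitely many exceptions. Then $v'(C)<\omega(C)$ for every $C$. From now on $\widetilde M$, $W$ and $g$ refer to $X'$. Put $\Theta=\omega+dd^c(\zeta g)$.

*Step 2: $\Theta$ has positive integral against every nonzero closed positive current $T$ on $M$.* By Lemma 1(a), $T$ has no mass at the centres. Near them $J$ is integrable, so $T$ has plurisubharmonic potentials. Pulling these back lifts $T$ to a closed positive current on $\widetilde M$. Remove its part on the exceptional locus using Lemma 1(b), and call the result $\widetilde T$. The integral in question equals $([\omega]-W)\cdot[\widetilde T]$.

For rational $\lambda>1$ close to $1$, a multiple of $[\omega]-\lambda W$ is represented by an effective curve $\Gamma$, by (T). Lemma 1(b) gives
$$\widetilde T=\sum t_jC_j+R,\qquad t_j\ge0,$$
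where the $C_j$ are the nonexceptional components of $\Gamma$, and $R$ is closed, positive, and has no mass on $\Gamma$ or on the exceptional locus.

By Step 1, $([\omega]-W)\cdot C_j>0$. By Lemma 1(c), $([\omega]-\lambda W)\cdot[R]\ge0$, and so
$$([\omega]-W)\cdot[R]\ge(1-1/\lambda)\,R(\omega).$$
This is positive unless $R=0$. Since $\widetilde T\ne0$, the claim follows.

*Step 3: duality.* On the bundle of complex tangent lines of $M$, define $f(L)=\Theta(L)$ away from the centres and $f(L)=\omega(L)$ over them. Since $dd^cg\ge0$, the function $f$ is lower semicontinuous. So it is an increasing limit of continuous functions $f_n$.

The probability measures that define closed currents form a compact set. By Step 2 and monotone convergence, a single $f_n$ has positive integral against all of them.

It follows that $f_n+d\gamma>0$ for some smooth 1-form $\gamma$. Otherwise, the Hahn–Banach theorem would separate the affine space $\{f_n+d\gamma\}$ from the open cone of positive functions. This would give a probability measure that annihilates all $d\gamma$ and has $\int f_n\le0$, a contradiction.

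Thus $\Theta+d\gamma$ tames $J$ away from the centres, and $\omega+d\gamma$ tames $J$ at the centres.

*Step 4: normalization.* Suppose two closed forms $\eta_0,\eta_1$ tame $J$ near a point, and let $\rho$ be the distance to that point. Write $\eta_1-\eta_0=d\gamma'$ with $|\gamma'|=O(\rho)$. Choose a cutoff $\chi$ with small support, equal to one near the point, with $\rho|d\chi|$ small. Then $\eta_0+d(\chi\gamma')$ tames $J$ and equals $\eta_1$ near the point.

Use this to modify $\gamma$ so that $\omega+d\gamma$ equals $\omega$ near the nodes and $\varphi_*\omega_0$ near the centres. Then $\Theta+d\gamma$ still tames $J$, and equals $dd^c(\pi|z|^2+g)$ on a small punctured ball about each centre.

Since $X'$ is strictly larger than $X$, (4) shows that $g-\psi\to-\infty$ at $0$. Replace $\pi|z|^2+g$ by its regularized maximum with $\psi-\Lambda$, for a large constant $\Lambda$. The new potential is strictly plurisubharmonic, is unchanged near the boundary of the ball, and equals $\psi-\Lambda$ near $0$.

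We obtain a taming form $\omega+d\beta$ for which conditions 2 and 3 hold up to closed 1-forms on balls and punctured balls. These sets are simply connected, so subtracting an exact form from $\beta$ finishes the proof. ∎

## 5. Proof of Theorem E

If $(u,J)\in\mathcal Z$ and $\delta$ is small, then
$$\beta_u=u_*(P_*\alpha_0-\alpha_0),$$
extended by zero, is an inflating form. So $\mathcal Z$ maps into $\mathcal G$.

**Inflating forms extend to nearby parameters.** Let $(\varphi_t,J_t)$ be a family, and let $\beta$ be inflating at $t_0$. For $t$ near $t_0$, choose diffeomorphisms $h_t$ supported in small balls about the centres, with $h_{t_0}=\mathrm{id}$ and $h_t\varphi_{t_0}=\varphi_t$ on a fixed neighbourhood of $0$.

The form $h_{t*}(\omega+d\beta)$ tames $J_t$. Near the centres this holds because $h_t$ is holomorphic there, and elsewhere it holds by compactness. If $\alpha$ is a primitive of $\omega$ on the balls, this form equals $\omega+d\beta_t$ with $\beta_t=h_{t*}(\beta+\alpha)-\alpha$. Adding a smooth exact form, continuously in $t$, restores condition 3. In particular, $\mathcal G$ is open.

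**The deformation.** Take a family $(\varphi_t,J_t)$ in $\mathcal G$ over a disc, with lifts $(u_t,J_t)\in\mathcal Z$ over the boundary. We must deform it, relative to the boundary, to a family that lifts to $\mathcal Z$.

We may assume that the family is radially constant near the boundary. A partition of unity then gives inflating forms $\beta_t$, continuous in $t$ and equal to $\beta_{u_t}$ on the boundary. Conditions 2 and 3 hold on neighbourhoods independent of $t$.

Fix a small $\varepsilon$, and replace $P_*\alpha_0$ by $P_{\varepsilon*}\alpha_0$ near the centres. This gives smooth forms $\beta_t^\varepsilon$ on $M$. All the forms
$$\omega_{t,s}=\omega+s\,d\beta^\varepsilon_t,\qquad 0\le s\le1,$$
tame $J_t$. So they are symplectic on $M$ and on the components of $D$.

Moser's argument gives isotopies $f_{t,s}$ with $f_{t,s}^*\omega=\omega_{t,s}$. To make them preserve $D$, use the primitive $\beta_t^\varepsilon-dh$. Here the function $h$ vanishes on $D$, and $dh$ agrees with $\beta_t^\varepsilon$ on the $\omega_{t,s}$-normal bundle of $D$. By condition 2, such an $h$ is obtained from a fixed linear extension operator away from the nodes. In particular $h=0$ when $\beta_t^\varepsilon$ vanishes along $D$.

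Let $A=dP_\varepsilon(0)$, a positive diagonal matrix for each component. Consider the homotopy
$$s\longmapsto\big(f_{t,s}\circ\varphi_t\circ A^s,\ (f_{t,s})_*J_t\big). \tag{5}$$
It stays in $\mathcal G$, because it preserves the homology classes of curves and the types of their branches. At $s=1$ it lifts to $\mathcal Z$: the embedding
$$u_t'=f_{t,1}\circ\varphi_t\circ P_\varepsilon$$
is symplectic and holomorphic on $(1+\varepsilon)X$.

**The boundary.** For $t$ in the boundary, the Moser flow is supported in the chart $u_t$. There it is the flow for the primitives
$$(1-s)\alpha_0+sP_{\varepsilon*}\alpha_0=\sum\mu_{j,s}\,d\theta_j/2\pi,$$
where the functions $\mu_{j,s}$ are torus invariant. This flow preserves the angles and pulls $\mu_{j,s}$ back to $\mu_{j,0}$. So its time-one map is $P_\varepsilon$, and $f_{t,1}$ is $P_\varepsilon^{-1}$ in this chart. Hence $u_t'=u_t$.

Attach an outer collar to the disc, on which the original family is radially constant. Let its coordinate $\tau$ decrease from $1$ to $0$. On the collar, perform the boundary construction with $\tau\sigma_\varepsilon$ in place of $\sigma_\varepsilon$. This extends (5) to a homotopy that still ends in $\mathcal Z$ and is constant at $\tau=0$. So all relative homotopy sets of $\mathcal Z\to\mathcal G$ vanish. ∎

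## 6. Proofs of Theorems A and B

First let $Y=M\setminus D$ as in §2, and let $X$ be rational. Put $c_*=\min(c,d)$.

**Lemma 3.** *Let $J\in\mathcal J$, and let $B$ be the class of an irreducible curve not contained in $D$. Put $j(B)=(B^2-K\cdot B)/2$. Then $j(B)\ge1$ and*
$$\omega(B)\ge c_{j(B)}(Y),\qquad \omega(B)\ge c_*,\qquad -K\cdot B\le\frac{4\,\omega(B)}{c_*},\qquad B^2\le\frac{\omega(B)^2}{2\operatorname{vol}Y}.$$

*Proof.* The last inequality holds because $b^+=1$. For $\mathbb{CP}^2$ and degree $e$, we have $j(B)=e(e+3)/2$ and $c_{j(B)}(Y)=ec$, and the claims follow.

In the polygonal case, let $\nu_j=(\nu_j',\nu_j'')\in\mathbb Z^2_{\ge0}$ be the primitive outward normal of the edge of $D_j$. Put $h_j=\max_\Omega\langle\nu_j,\cdot\rangle$. Then $[\omega]=\sum h_jD_j$. The axis spheres $\{z_2=0\}$ and $\{z_1=0\}$ have classes $F=\sum\nu_j''D_j$ and $F'=\sum\nu_j'D_j$.

The numbers $n_j=B\cdot D_j$ are nonnegative, so $B\cdot F$ and $B\cdot F'$ are too. Thus $B$ is a nonzero nef class on the toric surface. By Riemann–Roch and Demazure vanishing, its lattice polygon contains $j(B)+1\ge2$ lattice points. The outer boundary of this polygon has $\Omega$-length $\sum n_jh_j=\omega(B)$. By (E), $\omega(B)\ge c_{j(B)}(Y)$.

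Since $(c,0),(0,d)\in\Omega$,
$$\omega(B)\ge\max\big(c\,(B\cdot F'),\ d\,(B\cdot F)\big). \tag{6}$$
This gives $\omega(B)\geq c_*$. Finally, $-K\cdot B=\sum n_j+B\cdot F+B\cdot F'\le2(B\cdot F+B\cdot F')$, and (6) gives the third inequality. ∎

Let $C$ be obstructive, with strict transform of class $A=B-\sum m_jE_j$. With $\ell$ as in (2),
$$-(A^2-K\cdot A)=2\big(\ell-j(B)\big).$$

Under the hypothesis of Theorem A,
$$c_\ell(X)\ge v(C)\ge\omega(B)\ge c_{j(B)}(Y)>c_{j(B)+m}(X).$$
So $\ell\ge j(B)+m+1$, and $-(A^2-K\cdot A)>n$ for $n=2m+1$.

Under the hypothesis of Theorem B, put $a=\max a_i$. From $\sum m_jw_j\ge\omega(B)$ we get $\sum m_j\ge\omega(B)/a$. By Cauchy–Schwarz, also $\sum m_j^2\ge\omega(B)^2/(2\operatorname{vol}X)>B^2$. Hence
$$-(A^2-K\cdot A)>\omega(B)\Big(\frac1a-\frac4{c_*}\Big)\ge\frac{c_*}a-4>n .$$

In either case, take an $n$-disc in $\mathcal P$ with boundary in $\mathcal G$. By parametric isotopy extension, a family of compactly supported diffeomorphisms of $Y$ makes the charts independent of the parameter. The pulled-back structures then lift to one fixed manifold $\widetilde M$.

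Approximate them by a smooth generic family, unchanged near the centres and keeping $D$ holomorphic. A closed curve through a centre must leave the small coordinate ball, so it meets the region where we perturb. By (R) and the inequalities above, the new family has no obstructive curve.

Now push the family forward again. The perturbation is small, so the structures remain tame, and the boundary stays in $\mathcal G$ throughout the perturbation. Thus $\mathcal G\to\mathcal P$ is $n$-connected. By Theorem E, so is the frame map.

For general $X$ and $Y$, take a disc of frames with a lift of its boundary to $\mathrm{Emb}(X,Y)$. These embeddings extend to a rational $X'$ with $X\subset X'\subset\lambda X$. All the data lie in a polygonal $Y'$ with $\lambda^{-1}Y\subset Y'\subset Y$; for $\mathbb{CP}^2$, take $Y'=Y$. Here $\lambda>1$ is as close to $1$ as we wish.

The hypotheses persist for $(X',Y')$. For Theorem A, this is because $c_{j+m}(X)/c_j(Y)$ converges to $(\operatorname{vol}X/\operatorname{vol}Y)^{1/2}<1$. Apply the case already proved, and restrict to $X$. ∎

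## 7. Proof of Theorem C

First let $Y$ be polygonal. The class $F$ of the sphere $\{z_2=0\}$ has $F^2=0$, $K\cdot F=-2$ and $\omega(F)=c$.

**Only one curve can obstruct.** Let $(\varphi,J)\in\mathcal P$. Applying (T) to $F-E_1$ on the one-point blow-up gives an effective curve of class $F$ through the centre. Each of its components meets $F$ nonnegatively, by the proof of Lemma 3. So each has intersection number zero with $F$.

Let $B$ be the class of a component through the centre. Then $B\cdot D_j=0$ unless $\nu_j=(1,0)$. Since the $D_j$ generate homology, $B$ is a positive integer multiple of $F$. Comparing areas shows that the curve is irreducible. Call it $S$.

By adjunction, $S$ is an embedded sphere. It is unique because $F^2=0$. By Gromov compactness, it depends continuously on $(\varphi,J)$.

Any other irreducible curve $C$ through the centre has multiplicity at most $C\cdot F$ there. By (6),
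$$v(C)\le b\,(C\cdot F)<d\,(C\cdot F)\le\omega(C).$$
So only $S$ can be obstructive.

If $S$ meets the $z_2$-axis of the chart with multiplicity $p$, then $v(S)=\min(ap,b)$. Hence $\mathcal G=\mathcal P\simeq U(2)$ if $b<c$, and
$$\mathcal G=\{p\le k\}\qquad\text{if }c\le b. \tag{7}$$

**The topology of (7).** Let $G$ be the group of germs of biholomorphisms of $(\mathbb C^2,0)$, acting on $\mathcal P$ by change of chart. Choose a base point in $\mathcal Z$ for which the embedding is the inclusion and $S=\{z_2=0\}$. The orbit map $G\to\mathcal P$ is a weak equivalence, as one sees on 1-jets.

The $k$-jet of $S$ in the chart defines an equivariant map from $\mathcal P$ to the manifold of $k$-jets of smooth complex curves through $0$. The group $G$ acts transitively on this manifold, with local sections. So $G$ and $\mathcal P$ are fibre bundles over it. The orbit map is therefore a weak equivalence on fibres, and hence over every open subset of the base. It follows that
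$$\mathcal G\simeq\{h=(h_1,h_2)\in G:\ \operatorname{ord}_th_2(0,t)\le k\}.$$

Truncate $h$ at order $k$, and write $h_1(0,t)=xt+\cdots$ and $h_2(0,t)=y_1t+\dots+y_kt^k$. The map $h\mapsto(\det dh(0),x,y)$ is a bundle with affine fibres over $\mathbb C^*\times Q$, where
$$Q=\{(x,y)\in\mathbb C\times\mathbb C^k:\ (x,y_1)\ne0,\ y\ne0\}.$$

If $k=1$, then $Q=\mathbb C\times\mathbb C^*$, and the diagonal torus maps to $\mathbb C^*\times Q$ by an equivalence.

If $k\ge2$, then $Q$ is the union of the open sets
$$\{y_1\ne0\}\simeq S^1\qquad\text{and}\qquad\{x\ne0,\ (y_2,\dots,y_k)\ne0\}\simeq S^1\times S^{2k-3}.$$
Up to homotopy, their intersection is the product of these two spaces and the inclusions are the projections. So $Q$ is their join:
$$Q\simeq S^1*(S^1\times S^{2k-3})\simeq\Sigma^2(S^1\times S^{2k-3})\simeq S^3\vee S^{2k-1}\vee S^{2k}.$$
In this case, and when $b<c$, the fundamental group is $\mathbb Z$ and is detected by the determinant of the frame. The determinant of $\Phi$ has winding number zero, so $\Phi$ is contractible.

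**General targets.** Choose polygonal domains $Y_j$ with $(1-\frac1j)Y\subset Y_j\subset(1-\frac1{j+1})Y$. Put $\lambda=(1-\frac1{j+2})/(1-\frac1j)$. For large $j$,
$$Y_j\subset Y_{j+1}\subset\lambda Y_j\subset\lambda Y_{j+1}\subset Y .$$
Moreover, all these domains contain $E$, have the same $k$, and fall under the same case of the theorem.

Let $Y'$ be $Y_j$ or $Y_{j+1}$. The pairs $(E,Y')$ and $(\lambda^{-1}E,Y')$ have the same set $\mathcal G$. By Theorem E, restriction $\mathrm{Emb}(E,Y')\to\mathrm{Emb}(\lambda^{-1}E,Y')$ is a weak equivalence. After rescaling, this map is homotopic to the inclusion $\mathrm{Emb}(E,Y')\to\mathrm{Emb}(E,\lambda Y')$, through conjugation by dilations.

By the two-out-of-six property, $\mathrm{Emb}(E,Y_j)\to\mathrm{Emb}(E,Y_{j+1})$ is a weak equivalence. Every compact family of embeddings into $Y$ lies in some $Y_j$, so the theorem follows. ∎

## 8. Proof of Theorem D

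Take $M=\mathbb{CP}^2$, with $D$ a line.

The condition $b\le7a$ implies $b<21c/8$. If $b\le6a$, this follows from $ab<c^2$. If $6a\le b\le7a$, it follows from $a+b=c_9(E)<c_9(B(c))=3c$. So we assume $b<21c/8$.

For $(\varphi,J)\in\mathcal P$, there is a unique $J$-line $L$ tangent to the $z_2$-axis at the centre, and it varies continuously [Gr]. Write
$$v_j(C)=\sum_{\text{branches}}\min(p,jq).$$
This is the sum of the multiplicities of $C$ at the first $j$ infinitely near points along that axis.

**Lemma 4.** *No irreducible curve $C$ of degree $e\ge3$ is obstructive.*

*Proof.* We may assume that $C$ passes through the centre. By (T), the class $3[L]-2E_1-E_2-\dots-E_7$ is effective on the blow-up for the weights $(1,7)$. If $e\ge4$, then $C$ is not one of its components, so
$$v_1(C)+v_7(C)\le3e. \tag{8}$$
Since $v_7\le7v_1$, this gives $v_7(C)\le21e/8$.

If $e=3$, then $v_2(C)\le C\cdot L=3$. This leaves three possibilities:

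* all branches have $p\le q$, and $\sum p\le3$;
* there is a single branch, of type $(3,2)$;
* one branch has $p>q=1$, and there is at most one other, which has $p=1$.

In each case $v_7(C)\le8$. So $v_7(C)\le8e/3$ for all $e\ge3$. If $b\ge7a$, we conclude that
$$v(C)\le\tfrac b7\,v_7(C)\le\tfrac{8b}{21}\,e<ce .$$

Now let $b<7a$. Enlarging $E$ slightly, we may assume that $a,b$ are rational and $E$ still embeds. Consider the multiplicities $m_j$ on the blow-up for $(a,b)$. The contribution of a branch of type $(p,q)$ to $\sum m_j$ is:

* $p$ if $p\le q$, since the branch passes through only the first centre;
* at most $p+q-1$ if $q<p<7q$, by the Euclidean algorithm;
* at most $7q$ if $p\ge7q$, since it passes through only the centres on the axis.

Each contribution is less than $\min(p,q)+\min(p,7q)$. So (8) gives $\sum m_j<3e$ for $e\ge4$. For $e=3$, the list of possibilities gives $\sum m_j\le8$.

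Thus the strict transform has $-K\cdot A\ge1$, and adjunction gives $A^2-K\cdot A\ge0$. In the notation of §6, this says $\ell\le j(B)$. Since the closed ellipsoid embeds in the open ball,
$$v(C)\le c_\ell(E)\le c_{j(B)}(E)<ce .\qquad∎$$

**Splitting off $U(2)$.** The group $U(2)$ acts on $\mathcal P$ through its action on the ball, and it preserves $\mathcal G$. By tameness, the complex linear part of $d\varphi(0)$ is invertible. Its unitary part defines an equivariant weak equivalence $\mathcal P\to U(2)$.

Let $\mathcal P'$ be the fibre over the identity. Then $\mathcal P'$ is weakly contractible, and $\mathcal G=U(2)\times\mathcal F$ with $\mathcal F=\mathcal G\cap\mathcal P'$.

Lines and irreducible conics are embedded, by adjunction. So they have $v=\min(ap,b)$, where $p$ is the order of contact with the $z_2$-axis. If $b<c$, none is obstructive, and $\mathcal F=\mathcal P'$. Assume from now on that $c\le b$.

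**Lines.** A line is obstructive exactly when $p\ge k+1$. Since $L$ has $p\ge2$ and $\mathcal G$ is nonempty, $k\ge2$. In the chart, write $L$ as
$$z_1=\xi_2z_2^2+\xi_3z_2^3+\cdots .$$
The pairs with no obstructive line form the open set $\mathcal W=\{(\xi_2,\dots,\xi_k)\ne0\}\subset\mathcal P'$.

The shears $(z_1,z_2)\mapsto(z_1+\sum_{j=2}^kt_jz_2^j,\ z_2)$ act on $\mathcal P'$ and translate $(\xi_2,\dots,\xi_k)$. Hence $\mathcal P'$ is the product of $\mathbb C^{k-1}$ with a weakly contractible space. It follows that
$$\mathcal W\simeq S^{2k-3},\qquad \mathcal U:=\{\xi_2\ne0\}\simeq S^1 .$$
If $b<2c$, no conic is obstructive, so $\mathcal F=\mathcal W$.

**Conics.** Let $2c\le b$. An irreducible conic is obstructive exactly when $p\ge l+1$. Note that $l\in\{2k,2k+1\}$, so $l\ge4$. Outside $\mathcal U$ there is no such conic, since it would meet $L$ with multiplicity at least three.

By (T), the class $2[L]-E_1-\dots-E_5$ is effective on the blow-up for $(1,5)$. Since $W\cdot Z\le0$ on exceptional components, its image in $M$ is a curve of degree two with $v_5\ge5$. On $\mathcal U$, every line has $v_5\le2$. So this curve is an irreducible conic with $p\ge5$.

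Two distinct such conics would meet with multiplicity at least five, so the conic is unique. By Gromov compactness in the blow-up, it varies continuously over $\mathcal U$. Write it as
$$z_1=\eta_5z_2^5+\eta_6z_2^6+\cdots .$$
Then $\mathcal F=\mathcal W\setminus\mathcal S$, where $\mathcal S=\{\eta_5=\dots=\eta_l=0\}\subset\mathcal U$.

Shears with terms of degrees $5,\dots,l$ preserve $\mathcal U$ and translate $(\eta_5,\dots,\eta_l)$. Therefore
$$(\mathcal U,\ \mathcal U\cap\mathcal F)\cong\mathcal S\times(\mathbb C^{l-4},\ \mathbb C^{l-4}\setminus0),\qquad \mathcal S\simeq S^1. \tag{9}$$

If $k=2$, then $\mathcal W=\mathcal U$, and nonemptiness forces $l=5$. So $\mathcal F\simeq T^2$.

If $k\ge3$, put $n=2l-9\ge2k-3\ge3$. The open sets $\mathcal F$ and $\mathcal U$ cover $\mathcal W$. By (9), the pair $(\mathcal U,\mathcal U\cap\mathcal F)$ is $n$-connected, and hence so is $(\mathcal W,\mathcal F)$. Thus $\mathcal F$ is simply connected, and the equivalence $S^{2k-3}\to\mathcal W$ lifts to $\mathcal F$ up to homotopy.

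By excision, $H_*(\mathcal W,\mathcal F)$ is $\mathbb Z$ in degrees $n+1$ and $n+2$, and zero otherwise. The connecting map sends its generators to the classes of $S^n$ and $S^1\times S^n$ in $\mathcal U\cap\mathcal F$.

Since $\mathcal F$ is simply connected, the map $S^1\times S^n\to\mathcal F$ extends over a disc attached along $S^1$. The resulting complex is homotopy equivalent to $S^n\vee S^{n+1}$. We obtain a map
$$S^{2k-3}\vee S^n\vee S^{n+1}\longrightarrow\mathcal F .$$
By the exact sequence of the pair, it is an isomorphism on homology. Both spaces are simply connected, so it is a weak equivalence. ∎
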